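\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title{A note on the number of irrational odd zeta values in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every arithmetic progression of odd integers contains at least $s^{2/3-o(1)}$ terms $k\leqslant s$ for which $\zeta(k)$ is irrational. The bound is uniform for moduli $q=o(\log s/\log\log s)$, and it remains true if we count only the values lying outside a given number field. The proof uses an auxiliary function of $\varphi(q)$ variables and a non-vanishing argument based on Poisson summation.
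\end{abstract}

\section{Introduction}

For an integer $k\geqslant 2$, let $\zeta(k):=\sum_{m\geqslant 1}m^{-k}$. The \emph{odd zeta values} $\zeta(3),\zeta(5),\zeta(7),\ldots$ are all expected to be irrational. Writing $\varphi$ for Euler's function, we prove the following.

\begin{theorem}\label{main_thm}
Let $q\geqslant2$ be even and let $a$ be odd. There is a constant $c(q)>0$ such that, for all sufficiently large $s$,
\[ \#\left\{k\in[3,s] \mid k\equiv a \ (\mathrm{mod}\ q),\ \zeta(k)\notin\Q\right\}\geqslant c(q)\left(\frac{s}{(\log s)^{\varphi(q)}}\right)^{2/3}. \]
\end{theorem}

This is a special case of a statement which is uniform in all the data.

\begin{theorem}\label{uniform_thm}
There is an absolute constant $B>0$ with the following property. Let $q\geqslant2$ be even, let $a$ be odd, and let $\KK\subset\CC$ be a number field of degree $\kappa$. For an integer $s\geqslant3$, put
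\[ X:=\frac{s}{\left((q\kappa)^{B}\log s\right)^{\varphi(q)}}. \]
If $X\geqslant\sqrt{s}$, then
\[ \#\left\{k\in[X,s] \mid k\equiv a \ (\mathrm{mod}\ q),\ \zeta(k)\notin\KK\right\}\geqslant X^{2/3}. \]
\end{theorem}

In particular, for fixed $\KK$ the count is at least $s^{2/3-o(1)}$ uniformly for $q=o(\log s/\log\log s)$. Moreover, the least $k\geqslant 3$ with $k\equiv a \pmod q$ and $\zeta(k)\notin\KK$ is at most $(q\kappa)^{B'\varphi(q)}$, where $B'$ is another absolute constant.

We recall some earlier work. Let $N_s$ be the number of odd $k\in[3,s]$ with $\zeta(k)\notin\Q$. The irrationality of $\zeta(3)$ is due to Ap\'ery \cite{Ape1979}, and a proof for $\zeta(5)$ was posted by Fauzan \cite{Fau2026+} in 2026. The theorem of Rivoal and Ball \cite{Riv2000,BR2001} gives $N_s\geqslant(1-o(1))(\log s)/(1+\log2)$. Starting from ideas of Zudilin \cite{Zud2018} and Sprang \cite{Spr2018+}, Fischler, Sprang and Zudilin \cite{FSZ2019} found a way to eliminate prescribed zeta values from linear forms. With this technique, Lai and Yu \cite{LY2020} reached $N_s\geqslant1.19\sqrt{s/\log s}$ for large $s$, and Lai \cite{Lai2025} raised the constant to $1.284$. Most recently, Fischler, Lai, Sprang and Zudilin \cite{FLSZ2026+} used Hankel determinants to obtain
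\[ N_s\geqslant 2.78\sqrt{\frac{s\log\log s}{\log s}}. \]
For the dimension of the $\Q$-span of the odd zeta values up to $\zeta(s)$, Fischler \cite{Fis2021+} proved the lower bound $0.21\sqrt{s/\log s}$. Information on the position of the irrational values can be found in \cite{Zud2002,Fis2013}.

None of these results applies to a prescribed residue class modulo $q\geqslant4$. Theorem \ref{main_thm} replaces the exponent $1/2$ by $2/3$, and does so inside each class. We are not able to reach a positive proportion; see Remark \ref{rem_limit}.

Our proof has three ingredients. First, we select the residue class by expanding functions of $\varphi(q)$ variables in a direction whose coordinates are roots of unity. Secondly, we eliminate the irrational values with the help of the multipliers $p^{-k}$, for about $s^{1/3}$ primes $p$, and of differential operators of order about $s^{1/3}$. Thirdly, we show by Poisson summation that the resulting function cannot vanish to high order at all integer points of a large cube. The idea of eliminating by means of multipliers comes from \cite{Zud2018,Spr2018+,FSZ2019}. The use in this subject of non-explicit coefficients, and of denominators whose logarithm grows only like $\log s$, comes from \cite{Fis2021+}. The general scheme is the classical one of Siegel, Gelfond and Schneider.

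\bigskip

The auxiliary functions are introduced in \S\ref{sec_2}. Their arithmetic is treated in \S\ref{sec_3}, and \S\ref{sec_4} contains two analytic lemmas. The elimination is carried out in \S\ref{sec_5}. In \S\ref{sec_6} we establish the non-vanishing and deduce both theorems.

\section{Auxiliary functions and linear forms}\label{sec_2}

\subsection{Parameters}

Fix $q,a,\KK,\kappa,s,X$ as in Theorem \ref{uniform_thm}, with $X\geqslant\sqrt s$. Put $d:=\varphi(q)$, $L:=\log s$ and
\[ \cI:=\left\{k\in[X,s]\mid k\equiv a\ (\mathrm{mod}\ q),\ \zeta(k)\notin\KK\right\}. \]
Let $A:=(q\kappa)^{B_0}$, where $B_0$ is a sufficiently large absolute constant. The constant $B$ is taken sufficiently large in terms of $B_0$. We use two conventions throughout.
\begin{itemize}
\item The notation $f\ll g$, or $f=O(g)$, means that $|f|\leqslant(q\kappa)^{C}g$ for an absolute constant $C$ which does not depend on $B_0$ or $B$. Since $q\geqslant 2$, we may assume that $A$ exceeds each of the finitely many implied constants in the proof.
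\item The integer $n$ tends to $+\infty$ while all the above data remain fixed. Every statement involving $n$ is made for sufficiently large $n$. Factors which are independent of $n$, or polynomial in $n$, are absorbed in $e^{o(n)}$, and hence in $s^{O(n)}$.
\end{itemize}

Define
\[ P:=X^{1/3},\qquad J:=\lceil A^3PL\rceil,\qquad \Lambda:=\lceil A^4L\rceil,\qquad S:=\lfloor s/2\rfloor, \]
and let $\cP$ be the set of primes in $(P,2P]$. We have $X\geqslant\sqrt s\geqslant s/X\geqslant2^B$. Hence $P\geqslant2$ and $L/6\leqslant\log P\leqslant L$, and Chebyshev's estimates give
\begin{equation}\label{est_P}
P/L\ll|\cP|\ll P/L.
\end{equation}
If $B$ is large enough, then
\begin{equation}\label{room}
(2\Lambda+1)^d\left(\lceil X\rceil+J+2qP|\cP|J\right)\leqslant S.
\end{equation}
Indeed, the second factor is $\ll A^3X$, so the left-hand side is
\[ \ll A^3(5A^4L)^dX=A^3\left(5A^4(q\kappa)^{-B}\right)^ds. \]
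In particular, $S+J\leqslant s$.

\subsection{Cyclotomic coordinates}

Write $\ii:=\sqrt{-1}$, $\ee(x):=\exp(2\pi\ii x)$ and $\omega:=\ee(1/q)$. The ring $\Z[\omega]$ has a $\Z$-basis $v_1=1,v_2,\ldots,v_d$, consisting of roots of unity, in which every power of $\omega$ has coordinates in $\{0,\pm1\}$. If $q$ is a power of a prime $\ell$, the power basis has this property, because $\omega^j=-\sum_{r=1}^{\ell-1}\omega^{j-rq/\ell}$ for $\varphi(q)\leqslant j<q$. In general, one multiplies together the bases attached to the prime powers exactly dividing $q$.

Put $v:=(v_1,\ldots,v_d)$. For $0\leqslant\nu<q$, let $b_\nu\in\{0,\pm1\}^d$ be the vector with $b_\nu\cdot v=\omega^\nu$, where the dot is the standard bilinear product on $\CC^d$. Thus
\[ b_0=(1,0,\ldots,0),\qquad b_{\nu+q/2}=-b_\nu\quad(0\leqslant\nu<q/2). \]
For $t=(t_1,\ldots,t_d)$, we set
\[ \partial:=\sum_{l=1}^dv_l\frac{\partial}{\partial t_l},\qquad \DD(R):=\{t\in\CC^d\mid \max_l|t_l|\leqslant R\},\qquad \cZ_n:=\Z^d\cap[-n,n]^d. \]
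Since $\partial^jf(t)$ is the $j$-th derivative of $\tau\mapsto f(t+\tau v)$ at $0$, Cauchy's inequality gives
\begin{equation}\label{cauchy}
|\partial^jf(t)|\leqslant j!\,4^j\max_{|\tau|\leqslant1/4}|f(t+\tau v)|.
\end{equation}

\subsection{Auxiliary functions}

Let $N:=10dn$, $w:=q(2N+1)$ and $K:=(d+1)w$, so that $n\leqslant K\ll n$. The polynomial
\[ W(t):=\prod_{\nu=0}^{q/2-1}\binom{b_\nu\cdot t+N}{2N+1}^2 \]
has degree $w$. It is divisible by $(b_\nu\cdot t+m)^2$ for all $0\leqslant\nu<q$ and all integers $|m|\leqslant N$.

Unless otherwise stated, the indices $p,i,j,\nu$ range over $p\in\cP$, $0\leqslant i,j<J$ and $0\leqslant\nu<q$. Consider the polynomials
\[ Q_{p,i,j}(t):=W(t)\sum_{\substack{\mu\in\Z_{\geqslant0}^d\\ \mu_1+\cdots+\mu_d\leqslant dw}}c_{p,i,j,\mu}\binom{t_1}{\mu_1}\cdots\binom{t_d}{\mu_d}. \]
We call the vector $c=(c_{p,i,j,\mu})$ \emph{admissible} if its entries are integers of absolute value at most $s^n$. Our estimates will be uniform over admissible vectors. For such a vector, $Q_{p,i,j}$ has total degree at most $K$ and is integer-valued on $\Z^d$.

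A product of at most $m$ factors of modulus $\leqslant R+m$, divided by $m!$, has modulus at most $e^{R+m}$. Therefore
\begin{equation}\label{size_Q}
|Q_{p,i,j}(t)|\leqslant s^{O(n)},\qquad \left|\frac{Q_{p,i,j}(t)}{(b_\nu\cdot t+m)^2}\right|\leqslant s^{O(n)}\qquad(t\in\DD(10K),\ |m|\leqslant N).
\end{equation}

For $\rho\in\Z/p\Z$, define the meromorphic function
\[ h_{p,\rho}(y):=\sum_{\substack{m>N\\ m\equiv\rho\ (\mathrm{mod}\ p)}}\frac1{(y+m)^2}. \]
We have
\begin{equation}\label{size_h}
|h_{p,\rho}(y)|\leqslant40\qquad\text{if $|y+m|\geqslant1/4$ for all integers $m>N$.}
\end{equation}

\begin{definition}
For $\rho\in\Z/p\Z$ and $z\in\cZ_n$, we put
\begin{align*}
\Phi_{p,i,\nu,\rho}(t)&:=\sum_{j}\partial^j\big(Q_{p,i,j}(t)\,h_{p,\rho}(b_\nu\cdot t)\big),\\
F_z(\tau)&:=\sum_{p,i,\nu}\omega^{\nu(2-a)}\,\tau^i\,\Phi_{p,i,\nu,-b_\nu\cdot z}(z+\tau v).
\end{align*}
\end{definition}

By \eqref{cauchy}--\eqref{size_h}, the functions $\Phi_{p,i,\nu,\rho}$ are holomorphic and bounded by $s^{O(n)}$ on $\DD(4n)$.

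\subsection{Linear forms}

For $k\geqslant2$, define polynomials $G_k$ and $G_{k,\lambda}$ by
\begin{align}
G_k(t,\tau)&:=(-1)^kq(k-1)\sum_{p,i,j}p^{-k}\tau^i\Big(\partial+\frac{\partial}{\partial\tau}\Big)^j\big(Q_{p,i,j}(t)\,\tau^{k-2}\big)\notag\\
&=\sum_{\substack{\lambda\geqslant0\\ |\lambda-(k-2)|<J}}G_{k,\lambda}(t)\,\tau^\lambda.\label{def_G}
\end{align}
Each $G_{k,\lambda}$ is a linear combination of the polynomials $\partial^{j'}Q_{p,i,j}$ ($j'<J$), with rational coefficients independent of $n$. In particular, $\deg G_{k,\lambda}\leqslant K$.

The next lemma shows that the Taylor coefficients of $F_z$ are linear forms in $1$ and the zeta values of our residue class.

\begin{lemma}\label{lem_lin}
For $z\in\cZ_n$ and $|\tau|<1$, we have
\[ F_z(\tau)=\sum_{\substack{k\geqslant2\\ k\equiv a\ (\mathrm{mod}\ q)}}\zeta(k)\,G_k(z+\tau v,\tau)-E_z(\tau), \]
where
\[ E_z(\tau):=\sum_{p,i,j,\nu}\omega^{\nu(2-a)}\tau^i\sum_{\substack{-b_\nu\cdot z<m\leqslant N\\ m\equiv-b_\nu\cdot z\ (\mathrm{mod}\ p)}}\partial^j\left(\frac{Q_{p,i,j}(t)}{(b_\nu\cdot t+m)^2}\right)\bigg|_{t=z+\tau v}. \]
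Every $m$ in the last sum satisfies $|m|\leqslant N$, so the quotients are polynomials.
\end{lemma}

\begin{proof}
Let $y=b_\nu\cdot z$. Then $|y|\leqslant dn<N$, and $b_\nu\cdot(z+\tau v)=y+\omega^\nu\tau$. Completing the series, we get
\[ h_{p,-y}(y+\omega^\nu\tau)=\sum_{l\geqslant1}\frac1{(pl+\omega^\nu\tau)^2}-\sum_{\substack{-y<m\leqslant N\\ m\equiv-y\ (\mathrm{mod}\ p)}}\frac1{(y+\omega^\nu\tau+m)^2}. \]
The finite sum gives rise to $E_z$. The infinite one equals $\sum_{k\geqslant2}(-1)^k(k-1)\zeta(k)p^{-k}(\omega^\nu\tau)^{k-2}$. It remains to note that $\sum_\nu\omega^{\nu(k-a)}$ is $q$ if $k\equiv a\pmod q$, and $0$ otherwise.
\end{proof}

We make no assumption on $\zeta(k)$ for $k<X$, so we remove these terms. Put
\begin{gather}
U(t,\tau):=\sum_{\substack{2\leqslant k<X\\ k\equiv a\ (\mathrm{mod}\ q)}}\zeta(k)G_k(t,\tau)=:\sum_{0\leqslant\lambda<X+J}U_\lambda(t)\,\tau^\lambda,\notag\\
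F_z^*(\tau):=F_z(\tau)-U(z+\tau v,\tau).\label{def_Fstar}
\end{gather}
The polynomials $U_\lambda$ have degree at most $K$. By \eqref{cauchy} and \eqref{size_Q}, both $U_\lambda$ and $G_{k,\lambda}$ ($k\leqslant s$) are bounded by $s^{O(n)}$ on $\DD(K)$.

\section{Arithmetic properties}\label{sec_3}

Let $D_m$ be the least common multiple of $1,\ldots,m$, with $D_0=1$. Recall that $\log D_m\leqslant2m$. Put
\[ \Delta:=\prod_{r=1}^{s}D_{\lfloor K/r\rfloor},\qquad\text{so that}\qquad D_K^2\Delta\leqslant e^{2K(3+\log s)}=s^{O(n)}. \]
We begin with two standard facts.

\begin{lemma}\label{lem_der}
Let $f\in\Q[t]$ be integer-valued on $\Z^d$ and of total degree at most $K$. Then $\Delta\cdot\partial^{l}f(z)\in\Z[\omega]$ for all $z\in\Z^d$ and $0\leqslant l\leqslant s$.
\end{lemma}

\begin{proof}
On polynomials, the partial derivative in one variable equals $\sum_{m\geqslant1}(-1)^{m-1}\nabla^m/m$, where $\nabla$ is the forward difference in that variable. Hence a partial derivative of $f$ of total order $l$, evaluated at $z$, is a sum of integers divided by products $m_1\cdots m_l$ of positive integers with $m_1+\cdots+m_l\leqslant K$. If we arrange that $m_1\geqslant\cdots\geqslant m_l$, then $m_r\leqslant K/r$ for each $r$. Thus $m_1\cdots m_l$ divides $\Delta$.
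\end{proof}

\begin{lemma}\label{lem_div}
For $|m|\leqslant N$, the polynomial $D_K^2\,Q_{p,i,j}(t)/(b_\nu\cdot t+m)^2$ is integer-valued on $\Z^d$.
\end{lemma}

\begin{proof}
The polynomial $g(y)=\binom{y+N}{2N+1}$ is integer-valued and vanishes at $-m$. So it is a $\Z$-linear combination of the $\binom{y+m}{r}$ with $1\leqslant r\leqslant2N+1$. Since $\binom{y+m}{r}/(y+m)=\binom{y+m-1}{r-1}/r$, the polynomial $D_K\,g(y)/(y+m)$ is integer-valued. This proves the lemma for $\nu<q/2$. For the other $\nu$, replace $m$ by $-m$.
\end{proof}

\begin{lemma}\label{lem_liou}
Let $c$ be admissible. Each of the following numbers either vanishes or has absolute value at least $s^{-An/4}$:
\begin{itemize}
\item[\rm(i)] $G_{k,\lambda}(z)$, for $k\leqslant s$ and $z\in\{0,1,\ldots,K\}^d$;
\item[\rm(ii)] $(F_z^*)^{(l)}(0)$, for $z\in\cZ_n$ and $0\leqslant l<S$, provided that $G_k=0$ for all $k\in\cI$.
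\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha$ be one of these numbers. In case (ii), apply Lemma \ref{lem_lin}. The terms with $k<X$ have been subtracted, and those with $k\in\cI$ vanish. By \eqref{def_G}, those with $k>s$ are divisible by $\tau^{s-J}$, and hence by $\tau^S$. In the remaining terms we have $\zeta(k)\in\KK$.

In both cases, therefore, $\alpha$ is a linear combination of $e^{o(n)}$ numbers of the form
\[ \partial^{l'}Q_{p,i,j}(z)\qquad\text{or}\qquad \partial^{l'}\big(Q_{p,i,j}/(b_\nu\cdot t+m)^2\big)(z), \]
with $l'\leqslant S+J\leqslant s$ and $|m|\leqslant N$. The coefficients belong to a finite subset of $\KK(\omega)$ independent of $n$. By Lemmas \ref{lem_der} and \ref{lem_div}, there is a positive integer $C_0$, independent of $n$, such that $\beta:=C_0D_K^2\Delta\,\alpha$ is an algebraic integer.

An embedding of $\KK(\omega)$ into $\CC$ replaces $v$ by another vector whose entries have modulus $1$. So \eqref{cauchy} and \eqref{size_Q} show that all conjugates of $\beta$ are bounded by $s^{O(n)}$. There are at most $q\kappa$ of them. If $\alpha\neq0$, the norm of $\beta$ is a non-zero integer, and thus $|\alpha|\geqslant s^{-O(n)}\geqslant s^{-An/4}$.
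\end{proof}

\section{Asymptotic estimates}\label{sec_4}

We shall use Bernstein's inequality in the following weak form: a polynomial $f\in\CC[y]$ of degree at most $T$ satisfies
\begin{equation}\label{bernstein}
|f(y)|\leqslant\big(3\max(1,|y|/\delta)\big)^T\max_{[-\delta,\delta]}|f|\qquad(y\in\CC,\ \delta>0).
\end{equation}
It yields an explicit case of the two-constants theorem.

\begin{lemma}\label{lem_two}
Let $0<\delta,\varepsilon\leqslant1$. Let $g$ be holomorphic and bounded by $1$ on $|y|\leqslant4$, and bounded by $\varepsilon$ on $[-\delta,\delta]$. Then $|g(y)|\leqslant4\varepsilon^\gamma$ for $|y|\leqslant1$, where $\gamma=\log(4/3)/\log(4/\delta)$.
\end{lemma}

\begin{proof}
Let $T\geqslant0$ be the largest integer with $(\delta/4)^T\geqslant\varepsilon$. The $l$-th Taylor coefficient of $g$ has modulus at most $4^{-l}$. So the Taylor polynomial of order $T$ is bounded by $2(\delta/4)^T$ on $[-\delta,\delta]$, and hence by $2(3/4)^T$ on $|y|\leqslant1$, by \eqref{bernstein}. It follows that $|g(y)|\leqslant3(3/4)^T=4(3/4)^{T+1}\leqslant4\varepsilon^\gamma$ for $|y|\leqslant1$.
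\end{proof}

The next lemma is our main analytic tool. It is here that we need the linear independence of $v_1,\ldots,v_d$ over $\Q$.

\begin{lemma}\label{lem_poisson}
Let $\Xi$ be a finite subset of $\Q^d/\Z^d$, and let $J_\xi$ $(\xi\in\Xi)$ be positive integers, all independent of $n$, with
\[ (2\Lambda+1)^d\sum_{\xi\in\Xi}J_\xi\leqslant S. \]
Let $\Psi_{\xi,i}$ $(\xi\in\Xi$, $0\leqslant i<J_\xi)$ be holomorphic and bounded by $1$ on $\DD(4n)$. Suppose that, for every $z\in\cZ_n$, the function
\[ \sum_{\xi,i}\ee(\xi\cdot z)\,\tau^i\,\Psi_{\xi,i}(z+\tau v) \]
vanishes to order at least $S$ at $\tau=0$. If $n$ is large enough, independently of the functions $\Psi_{\xi,i}$, then
\[ |\Psi_{\xi,i}(t)|\leqslant e^{-\Lambda n/4}\qquad\text{for all $\xi$, $i$ and all } t\in\left[-\frac n{4d},\frac n{4d}\right]^d. \]
\end{lemma}

\begin{proof}
We fix representatives in $\Q^d$ for the elements of $\Xi$, and write $\|\cdot\|$ for the Euclidean norm.

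\emph{Step 1: localization.} Let $\widetilde\Psi_{\xi,i}$ be the part of the Taylor series of $\Psi_{\xi,i}$ at $0$ in which every exponent is at most $\Lambda n$. The coefficient of $t^\mu$ has modulus at most $(4n)^{-(\mu_1+\cdots+\mu_d)}$. Hence
\begin{equation}\label{trunc}
|\Psi_{\xi,i}-\widetilde\Psi_{\xi,i}|\leqslant d\,2^{d-\Lambda n}\quad\text{on }\DD(2n).
\end{equation}
Since $\max(1,x)\leqslant e^{x^2}$, we also have $|\widetilde\Psi_{\xi,i}(t)|\leqslant(\Lambda n+1)^d\exp(\Lambda\|t\|^2/(16n))$ on $\CC^d$. So the entire functions
\[ H_{\xi,i}(t):=\widetilde\Psi_{\xi,i}(t)\exp(-\Lambda\,t\cdot t/n) \]
satisfy
\begin{equation}\label{size_H}
|H_{\xi,i}(x+\ii y)|\leqslant(\Lambda n+1)^d\exp\left(-\frac{\Lambda\|x\|^2}{2n}+\frac{2\Lambda\|y\|^2}{n}\right)\qquad(x,y\in\R^d).
\end{equation}
Let $\widehat H_{\xi,i}(\eta):=\int_{\R^d}H_{\xi,i}(x)\ee(-\eta\cdot x)\,\mathrm{d}x$. Moving the domain of integration to $\R^d-\ii\pi n\eta/(2\Lambda)$, we obtain
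\begin{equation}\label{size_Hhat}
|\widehat H_{\xi,i}(\eta)|\leqslant e^{o(n)}\exp\left(-\frac{\pi^2n\|\eta\|^2}{2\Lambda}\right)\qquad\text{uniformly for }\eta\in\R^d.
\end{equation}

\emph{Step 2: interpolation.} Fix a pair $(\xi_0,i_0)$ and a point $\eta_0$ of the cube $\mathcal C:=[-\Lambda,\Lambda]^d$. Put $\theta:=\eta_0+\xi_0$ and $\Gamma_\xi:=\theta-\xi+\Z^d$. The sets $\Gamma_\xi$ are pairwise disjoint, and each has at most $(2\Lambda+1)^d$ points in $\mathcal C$. Two distinct points $\eta,\eta'$ of their union differ by a non-zero rational vector, so that $\eta\cdot v\neq\eta'\cdot v$. By Hermite interpolation, there is a polynomial $R$ of degree less than $S$ such that, for $\xi\in\Xi$, $0\leqslant i<J_\xi$ and $\eta\in\Gamma_\xi\cap\mathcal C$,
\begin{equation}\label{hermite}
R^{(i)}(2\pi\ii\,\eta\cdot v)=\begin{cases}1&\text{if }(\xi,i,\eta)=(\xi_0,i_0,\eta_0),\\0&\text{otherwise.}\end{cases}
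\end{equation}
We take $R$ of least degree. The nodes lie in a bounded set and their differences lie in a finite set, both independent of $n$ and $\eta_0$. Hence the coefficients of $R$ are bounded independently of $n$ and $\eta_0$.

\emph{Step 3: summation.} For $z\in\Z^d$, put
\begin{align*}
\sigma(z)&:=\ee(-\theta\cdot z)\,R\Big(\frac{\mathrm d}{\mathrm d\tau}\Big)\sum_{\xi,i}\ee(\xi\cdot z)\,\tau^iH_{\xi,i}(z+\tau v)\Big|_{\tau=0}\\
&=\sum_{\xi,i}\ee((\xi-\theta)\cdot z)\,\big(R^{(i)}(\partial)H_{\xi,i}\big)(z),
\end{align*}
where the equality follows from the Leibniz rule. If $z\in\cZ_n$, the first expression would vanish if we replaced $\widetilde\Psi_{\xi,i}$ by $\Psi_{\xi,i}$, because $\deg R<S$. Thus \eqref{trunc} and \eqref{cauchy} give $|\sigma(z)|\leqslant2^{-\Lambda n}e^{o(n)}$. If $z\notin\cZ_n$, then $\|z\|>n$, and \eqref{size_H} and \eqref{cauchy} give $|\sigma(z)|\leqslant e^{o(n)}\exp(-\Lambda\|z\|^2/(3n))$ uniformly in $z$. Altogether,
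\[ \sum_{z\in\Z^d}|\sigma(z)|\leqslant e^{-\Lambda n/3+o(n)}. \]
On the other hand, the Poisson summation formula gives
\[ \sum_{z\in\Z^d}\sigma(z)=\sum_{\xi,i}\sum_{\eta\in\Gamma_\xi}R^{(i)}(2\pi\ii\,\eta\cdot v)\,\widehat H_{\xi,i}(\eta). \]
By \eqref{hermite}, the terms with $\eta\in\mathcal C$ add up to $\widehat H_{\xi_0,i_0}(\eta_0)$. By \eqref{size_Hhat}, the others contribute at most $e^{-\Lambda n+o(n)}$. Hence $|\widehat H_{\xi_0,i_0}|\leqslant e^{-\Lambda n/3+o(n)}$ uniformly on $\mathcal C$.

Using \eqref{size_Hhat} outside $\mathcal C$, we conclude by Fourier inversion that $|H_{\xi_0,i_0}|\leqslant e^{-\Lambda n/3+o(n)}$ on $\R^d$. On the cube in the statement we have $\Lambda\,t\cdot t/n\leqslant\Lambda n/16$. Since $1/3-1/16>1/4$, the lemma follows from \eqref{trunc}.
\end{proof}

\section{Elimination procedure}\label{sec_5}

We need the following form of the box principle.

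\begin{lemma}\label{lem_box}
Let $V$ be a real normed space of dimension $M_0$, where $1\leqslant M_0\leqslant M$. Let $f_1,\ldots,f_M\in V$ have norm at most $Y>0$, and let $H\geqslant3$ be an integer. Then there are integers $c_1,\ldots,c_M$, not all zero, with $|c_l|\leqslant H$ and
\[ \|c_1f_1+\cdots+c_Mf_M\|\leqslant4MYH^{1-M/M_0}. \]
\end{lemma}

\begin{proof}
Call the right-hand side $\varepsilon$. The combinations with coefficients in $\{1,\ldots,H\}$ have norm at most $MYH$. If their mutual distances all exceeded $\varepsilon$, a comparison of volumes would give $H^M\leqslant(1+2MYH/\varepsilon)^{M_0}$. This means $H^{M/M_0}\leqslant2$, which is false.
\end{proof}

\begin{lemma}\label{eli}
Suppose that $|\cI|<X^{2/3}$. Then there is a non-zero admissible vector $c$ such that, for every $z\in\cZ_n$, the function $F_z^*$ vanishes to order at least $S$ at $\tau=0$.
\end{lemma}

\begin{proof}
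Let $T:=\lceil ALn\rceil$, and let $\widetilde h_{p,\rho}$ be the sum of the terms of degree less than $T$ in the Taylor series of $h_{p,\rho}$ at $0$. Since \eqref{size_h} applies on $|y|\leqslant N$, we have $|h_{p,\rho}-\widetilde h_{p,\rho}|\leqslant80\cdot2^{-T}$ on $|y|\leqslant N/2$. Define the polynomial $\widetilde\Phi_{p,i,\nu,\rho}$ like $\Phi_{p,i,\nu,\rho}$, with $\widetilde h_{p,\rho}$ in place of $h_{p,\rho}$. By \eqref{cauchy} and \eqref{size_Q}, every admissible $c$ satisfies
\begin{equation}\label{Phi_trunc}
|\Phi_{p,i,\nu,\rho}-\widetilde\Phi_{p,i,\nu,\rho}|\leqslant s^{O(n)}2^{-T}\leqslant s^{-An/2}\quad\text{on }\DD(2n).
\end{equation}

We shall apply Lemma \ref{lem_box} to the linear map which sends $c$ to the collection of polynomials
\begin{equation}\label{collection}
\widetilde\Phi_{p,i,\nu,\rho}\quad(\text{all }p,i,\nu,\rho),\qquad G_{k,\lambda}\quad(k\in\cI,\text{ all }\lambda),\qquad U_\lambda\quad(\text{all }\lambda).
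\end{equation}
The norm of such a collection is the largest of the supremum norms of its members, taken on $\DD(2n)$ for the first family and on $\DD(K)$ for the other two. The images of the standard basis vectors have norm at most $s^{O(n)}$.

Let $\cN:=\binom{K+d}{d}$ be the dimension of the space of polynomials in $t$ of degree at most $K$. Since $(1+1/d)^d<3$, the number of unknowns is
\[ M=|\cP|J^2\binom{dw+d}{d}\geqslant\frac13|\cP|J^2\cN. \]
We now bound the complex dimension needed for each family in \eqref{collection}.

Choose linear coordinates in which $b_\nu\cdot t$ is the first variable. Then $\widetilde\Phi_{p,i,\nu,\rho}$ has degree less than $K+T$ in this variable, and total degree at most $K$ in the others. So it lies in a space, independent of $c$, of dimension
\[ (K+T)\binom{K+d-1}{d-1}=\frac{d(K+T)}{K+d}\,\cN\ll AL\cN. \]
There are at most $2qP|\cP|J$ such polynomials. As $J\geqslant A^3PL$, the first family contributes $\ll APL|\cP|J\cN\ll A^{-2}M$.

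By \eqref{def_G}, the second family contributes at most $2J|\cI|\cN$. This is $\ll A^{-3}M$, because $|\cI|<P^2\ll A^{-3}|\cP|J$ by \eqref{est_P}. The third family contributes at most $(P^3+J+1)\cN$, which is also $\ll A^{-3}M$.

Thus the target space has real dimension $M_0\ll A^{-2}M$, and so $M_0\leqslant M/A$. Lemma \ref{lem_box}, with $H=s^n$, provides a non-zero admissible $c$ for which the collection \eqref{collection} has norm at most $s^{O(n)-An}\leqslant s^{-An/2}$.

By Lemma \ref{lem_liou}(i), each $G_{k,\lambda}$ with $k\in\cI$ vanishes on $\{0,1,\ldots,K\}^d$. Its degree is at most $K$, so it is zero. Hence $G_k=0$ for all $k\in\cI$. Furthermore, \eqref{def_Fstar} and \eqref{Phi_trunc} show that
\[ |F_z^*(\tau)|\leqslant s^{-An/2}e^{o(n)}\qquad(z\in\cZ_n,\ |\tau|\leqslant1/4). \]
By Cauchy's inequality, $|(F_z^*)^{(l)}(0)|<s^{-An/4}$ for $0\leqslant l<S$. These derivatives therefore vanish, by Lemma \ref{lem_liou}(ii).
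\end{proof}

\section{Non-vanishing}\label{sec_6}

The following lemma does not use any assumption on $\cI$.

\begin{lemma}\label{lem_nonvan}
Let $c$ be admissible. Suppose that, for every $z\in\cZ_n$, the function $F_z^*$ vanishes to order at least $S$ at $\tau=0$. Then $c=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: separating the characters.} For $r\in\Z/p\Z$, put
\[ \widehat\Phi_{p,i,\nu,r}:=\frac1p\sum_{\rho\in\Z/p\Z}\ee(r\rho/p)\,\Phi_{p,i,\nu,\rho}. \]
Then, for every integer $y$,
\begin{equation}\label{inversion}
\Phi_{p,i,\nu,-y}=\sum_{r\in\Z/p\Z}\ee(ry/p)\,\widehat\Phi_{p,i,\nu,r}.
\end{equation}
Let $\Xi\subset\Q^d/\Z^d$ be the set of all classes $rb_\nu/p$. It has at most $2qP|\cP|$ non-zero elements. Put $J_0:=\lceil X\rceil+J$, and $J_\xi:=J$ for $\xi\neq0$. By \eqref{inversion},
\[ F_z^*(\tau)=\sum_{\xi\in\Xi}\ \sum_{0\leqslant i<J_\xi}\ee(\xi\cdot z)\,\tau^i\,\Psi_{\xi,i}(z+\tau v), \]
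where, for $\xi\neq0$,
\[ \Psi_{\xi,i}:=\sum_{\substack{p,\nu,r\\ rb_\nu/p=\xi}}\omega^{\nu(2-a)}\,\widehat\Phi_{p,i,\nu,r}. \]
For $\xi=0$ we take the same sum (read as $0$ if $i\geqslant J$) and subtract $U_i$. All these functions are holomorphic and bounded by $s^{O(n)}$ on $\DD(4n)$. In view of \eqref{room}, we may divide by this bound and apply Lemma \ref{lem_poisson}. We obtain
\begin{equation}\label{Psi_small}
|\Psi_{\xi,i}(t)|\leqslant s^{O(n)-A^4n/4}\qquad\text{for }t\in\left[-\frac n{4d},\frac n{4d}\right]^d.
\end{equation}

\emph{Step 2: a function with few poles.} Suppose that $c\neq0$. Fix $p$ and $i$ such that some $Q_{p,i,j}$ is non-zero. Let $j_0$ be the largest such $j$, and write $Q:=Q_{p,i,j_0}$.

Let $1\leqslant r<p$, and suppose that $r'b_\nu/p'\equiv rb_0/p\pmod{\Z^d}$ with $p'\in\cP$. Then $p'=p$ and $p\nmid r'$. The last $d-1$ coordinates of $b_\nu$ are then divisible by $p$, so they are zero. Hence $(\nu,r')$ is $(0,r)$ or $(q/2,-r)$. Since $a$ is odd, this gives
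\[ \Psi_{rb_0/p,\,i}=\widehat\Phi_{p,i,0,r}-\widehat\Phi_{p,i,q/2,-r}. \]
Fix an integer $m$ with $N<m\leqslant N+K+1$; note that $m\leqslant2K$. Define
\[ \Theta:=\sum_{r=1}^{p-1}\Big(\ee(-rm/p)-\ee(-r(m+1)/p)\Big)\Psi_{rb_0/p,\,i}. \]
The factor in parentheses vanishes for $r=0$, so \eqref{inversion} gives
\[ \Theta(t)=\sum_{j\leqslant j_0}\partial^j\big(Q_{p,i,j}(t)f(t_1)\big)=\sum_{j\leqslant j_0}\sum_{l=0}^{j}\binom jl\,\partial^{j-l}Q_{p,i,j}(t)\,f^{(l)}(t_1), \]
where
\[ f(y):=h_{p,m}(y)-h_{p,m+1}(y)-h_{p,-m}(-y)+h_{p,-m-1}(-y). \]
All poles of $f$ are double, and they lie at integers congruent to $-m$ or $-m-1$ modulo $p$. The principal part of $f$ at $-m$ is $(y+m)^{-2}$.

\emph{Step 3: continuation to a pole.} Fix $t'\in[-n/(4d),n/(4d)]^{d-1}$; if $d=1$, this variable is absent. By Step 2, the function
\[ g(y):=\Theta(y,t')\left(\sin\frac{\pi(y+m)}p\,\sin\frac{\pi(y+m+1)}p\right)^{j_0+2} \]
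is entire, and
\begin{equation}\label{g_value}
g(-m)=(-1)^{j_0}(j_0+1)!\left(\frac\pi p\sin\frac\pi p\right)^{j_0+2}Q(-m,t').
\end{equation}
On the circle $|y|=8K+1/2$, we have $|\Theta(y,t')|\leqslant s^{O(n)}$ by \eqref{cauchy}--\eqref{size_h}. The trigonometric factor there is at most $\exp(O(JK/P))=s^{O(A^3n)}$. By the maximum principle, $|g|\leqslant Y$ on $|y|\leqslant8K$, for some $Y=s^{O(A^3n)}$. On the real axis the trigonometric factor is at most $1$ in modulus. Enlarging $Y$ if necessary, we deduce from \eqref{Psi_small} that $|g|\leqslant Ys^{-A^4n/4}$ on $[-n/(4d),n/(4d)]$.

Apply Lemma \ref{lem_two} to $g(2Ky)/Y$ with $\delta=n/(8dK)$. We have $1/\delta\ll1$, and so $1/\gamma\ll1$. Since $A$ is large, we get
\[ |g(-m)|\leqslant4Ys^{-\gamma A^4n/4}\leqslant s^{-2An}. \]
The constant in \eqref{g_value} takes finitely many values, which are non-zero and independent of $n$. Hence $|Q(-m,t')|\leqslant s^{-An}$ for all $t'\in[-n/(4d),n/(4d)]^{d-1}$. Applying \eqref{bernstein} to each coordinate of $t'$ in turn, we find
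\[ |Q(-m,t')|\leqslant(12dK/n)^{(d-1)K}s^{-An}=e^{O(n)}s^{-An}<1\qquad(t'\in[0,K]^{d-1}). \]
But $Q$ is integer-valued. So it vanishes at $(-m,t')$ for all $t'\in\{0,1,\ldots,K\}^{d-1}$ and for $K+1$ values of $m$. As $\deg Q\leqslant K$, we conclude that $Q=0$, contrary to the choice of $j_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform_thm}]
If $|\cI|<X^{2/3}$, then Lemma \ref{eli} produces, for large $n$, a non-zero admissible vector which is excluded by Lemma \ref{lem_nonvan}. Hence $|\cI|\geqslant X^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Take $\KK=\Q$ in Theorem \ref{uniform_thm}. For fixed $q$ and large $s$ we have $X\geqslant\sqrt s\geqslant3$. The result follows with $c(q)=q^{-2B\varphi(q)/3}$.
\end{proof}

\begin{remark}\label{rem_limit}
Up to logarithmic factors, the argument eliminates $PJ$ zeta values. It requires $P\leqslant J$ in Lemma \ref{eli}, and $P^2J\leqslant s$ in \eqref{room}. Taking $J$ larger than $P$ forces $\Lambda$ to be at least $J/P$ in Lemma \ref{lem_nonvan}, and then \eqref{room} requires $PJ^2\leqslant s$ as well. So $2/3$ is the best exponent that this construction gives.
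\end{remark}

\end{document}
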